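\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pdim}{\operatorname{pdim}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\depth}{\operatorname{depth}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Integral homology and random edge ideals]{Integral homology of random clique complexes and projective dimension of random edge ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I_G\subseteq R=\kk[x_1,\dots,x_n]$ be the ideal generated by the non-edges of a random graph $G\sim G(n,p)$. We show that if $p\le n^{-\gamma}$ for a fixed $\gamma>0$, then with high probability, over all fields at once, the projective dimension of $R/I_G$ is $n$ minus the size of a smallest maximal clique of $G$. This removes the restriction to characteristic zero from a theorem of Dochtermann and Newman and extends it through all critical windows. We also determine the ends of rows of the Betti table, and we find the depth asymptotically for all larger $p$ bounded away from $1$. The main ingredient is a vanishing theorem for the integral homology of random clique complexes. It proves two conjectures of Kahle: the sharp threshold for the vanishing of integral homology, and the bouquet of spheres conjecture.
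\end{abstract}
\maketitle

\section{Introduction}

Let $\kk$ be a field and $R=\kk[x_1,\dots,x_n]$. A graph $G$ on $V=[n]$ determines the \emph{coedge ideal} $I_G=\langle x_ix_j: i\ne j,\ ij\notin E(G)\rangle$, which is the Stanley--Reisner ideal of the clique complex of $G$. Taking $G$ to be the Erd\H{o}s--R\'enyi graph $G(n,p)$ gives a model of random quadratic monomial ideals, whose syzygies were studied by Erman and Yang \cite{EY}. Through Hochster's formula these syzygies are governed by the induced subcomplexes of the random clique complex $\Delta(n,p)$.

Dochtermann and Newman \cite{DN} considered $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$. They proved that with high probability (w.h.p.) $\reg(R/I_G)=d+1$ over any field, and that $\pdim(R/I_G)=n-(d+1)$ when $\kk=\Q$. For a general field they obtained
\[
n-(d+1)\le \pdim(R/I_G)\le n-d/2,
\]
and left open whether the lower bound is always the truth.

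This gap comes from an open problem about $\Delta(n,p)$ itself. Kahle \cite{Kah14} used Garland's spectral method to show that its $k$th rational homology group vanishes w.h.p.\ once $np^{k+1}\ge(k/2+1+\eps)\log n$, and that the constant $k/2+1$ is sharp. He conjectured the same for $\Z$ and for every field (see \cite[Conjecture 1.1]{DHK}). His \emph{bouquet of spheres conjecture} \cite[Conjecture 5.2]{Kah14} predicts that for $d\ge3$ and $1/(d+1)<\alpha<1/d$, the complex $\Delta(n,n^{-\alpha})$ is w.h.p.\ homotopy equivalent to a wedge of $d$-spheres. Spectral methods do not detect torsion. DeMarco, Hamm, and Kahn \cite{DHK} proved the threshold conjecture for $k=1$ over $\F_2$. Over $\Z$, the best exponent we know of in earlier work is that of \cite{Kah09}, which requires $np^{2k+1}\ge(2k+1+\eps)\log n$.

\subsection{Our results}
Write $\iota(G)$ for the smallest size of a maximal clique of $G$. Every graph satisfies $\pdim(R/I_G)\ge n-\iota(G)$. Our main theorem says that random graphs attain this bound throughout the range in which the Krull dimension is bounded.

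\begin{theorem}\label{thm:pdim}
Fix $\gamma>0$, let $p\le n^{-\gamma}$, and let $G\sim G(n,p)$. Then w.h.p., for all fields $\kk$ simultaneously,
\[
\pdim(R/I_G)=n-\iota(G)\qquad\text{and}\qquad \depth(R/I_G)=\iota(G).
\]
In particular, if $d\ge1$ and $p=n^{-\alpha}$ with $1/(d+1)\le\alpha<1/d$, then w.h.p.\ $\pdim(R/I_G)=n-(d+1)$ over every field.
\end{theorem}

The following consequence extends the description of the extremal Betti numbers given in \cite{DN} for $\kk=\Q$.

\begin{corollary}\label{cor:extremal}
Fix $d\ge1$ and $1/(d+1)<\alpha<1/d$, and let $G\sim G(n,n^{-\alpha})$. Then w.h.p., over every field, $\beta_{n-d-1,n}$ is the only extremal Betti number of $R/I_G$, and its value does not depend on the field.
\end{corollary}

Theorem \ref{thm:pdim} rests on a description of the integral homology of the large induced subcomplexes. Let $\Delta(S)$ be the clique complex of the induced graph $G[S]$. Call a complex \emph{$k$-acyclic} if its reduced integral homology vanishes in all degrees at most $k$. Let $\delta_k(G)$ be the least number of common neighbors of a $(k+1)$-clique, and put
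\[
a_k=\frac k2+1-\frac1{10(k+1)}.
\]
Since $a_k<k/2+1$, the range of the next theorem starts below Kahle's threshold.

\begin{theorem}\label{thm:structure}
Fix $k\ge0$ and $\gamma>0$, and let $G\sim G(n,p)$ with $p\le n^{-\gamma}$ and $np^{k+1}\ge a_k\log n$. Then w.h.p.\ the following holds for every $T\subseteq V$ with $|T|\le\delta_k(G)$. The complex $\Delta(V\setminus T)$ is $(k-1)$-acyclic, and $\tilde H_k(\Delta(V\setminus T);\Z)$ is free of rank equal to the number of maximal cliques of size $k+1$ in $G[V\setminus T]$.
\end{theorem}

Babson and Welker \cite{BW} introduced the higher vertex connectivity $\kappa^k_\kk(G)$, the least size of a set $T$ with $\tilde H_k(\Delta(V\setminus T);\kk)\ne0$. Working mainly over $\F_2$, they gave conditions on $k$ and $p$ under which it equals $\delta_k(G)$. The corresponding question over $\Q$ for $p=n^{-\alpha}$ is raised in \cite[Section 6.3]{DN}. We answer it over all fields. The case $k=0$ is classical \cite{BT}.

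\begin{corollary}\label{cor:rows}
Under the hypotheses of Theorem \ref{thm:structure}, w.h.p.\ $\kappa_\kk^k(G)=\delta_k(G)$ for every field $\kk$. The last nonzero entry in row $k+1$ of the Betti table of $R/I_G$ lies in column $n-k-1-\delta_k(G)$, and it equals the number of $(k+1)$-cliques with exactly $\delta_k(G)$ common neighbors.
\end{corollary}

We also obtain both conjectures of Kahle, in a sharper form.

\begin{theorem}\label{thm:kahle}
Fix $k\ge1$ and suppose that
\[
np^{k+1}\ge\Big(\frac k2+1\Big)\log n+\frac k2\log\log n+\omega(1).
\]
\begin{enumerate}
\item W.h.p.\ $\tilde H_i(\Delta(n,p);\Z)=0$ for all $i\le k$.
\item If moreover $d=k+1\ge3$ and $p=o(n^{-1/(d+1)})$, then w.h.p.\ $\Delta(n,p)$ is homotopy equivalent to a wedge of $d$-spheres.
\end{enumerate}
\end{theorem}

The lower bound on $p$ is best possible. With $-\omega(1)$ in place of $\omega(1)$, for a slowly growing $\omega(1)$, there are maximal $(k+1)$-cliques w.h.p.\ \cite[Lemma 2.2]{Kah14}, and these give nonzero homology by Theorem \ref{thm:structure}.

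Our last result gives an asymptotic form of Theorem \ref{thm:pdim} for denser graphs, including those with constant $p$.

\begin{theorem}\label{thm:dense}
Suppose that $p=n^{-o(1)}$ is bounded away from $1$, and let $G\sim G(n,p)$. For every fixed $\eps>0$, w.h.p.\ and over all fields simultaneously,
\[
(1-\eps)\frac{\log n}{\log(1/p)}\le\depth(R/I_G)\le\iota(G)\le(1+\eps)\frac{\log n}{\log(1/p)}.
\]
\end{theorem}

The idea of the proofs is to add vertices one at a time. A new vertex fills every cycle supported in its neighborhood, and we expose that neighborhood in two rounds. By induction on $k$, the vertices found in the first round let us construct generators for all $k$-cycles, each of which needs only $k+1$ further vertices. We choose from these generators a basis for the homology that still survives. The second round then fills each basis element with probability of order $p^{k+1}$. The surviving homology therefore decays geometrically, and it is gone after $O(p^{-k-1}\log n)$ steps.

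Some of our tools have antecedents. The chain contraction in Lemma \ref{lem:cone} is an acyclic carrier construction, like the cones used to prove coboundary expansion by Gromov \cite{Gro} and by Lubotzky, Meshulam, and Mozes \cite{LMM}. Tracking homology modulo a prime along a random process, and then taking a union bound over the primes allowed by Hadamard's inequality, is the strategy of Hoffman, Kahle, and Paquette \cite{HKP} for the Linial--Meshulam model. In that model, where the top faces are independent, the sharp integral threshold is due to \L uczak and Peled \cite{LP} and to Newman and Paquette \cite{NP}. The rational Betti numbers of $\Delta(n,p)$ in the critical window were studied by Roy and Yogeshwaran \cite{RY}. Finally, Booms, Erman, and Yang \cite{BEY} showed that for a range of $p$ the Betti table of $R/I_G$ does depend on the characteristic w.h.p., so our field independence cannot extend to the whole table.

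Section \ref{sec:prelim} collects background. Section \ref{sec:cones} contains three lemmas about cycles. In Section \ref{sec:uniform} we prove a vanishing theorem that is uniform in the dimension. It gives Theorem \ref{thm:dense}, and it already settles the problem of \cite{DN} and the bouquet of spheres conjecture for $p=n^{-\alpha}$. In Section \ref{sec:sharp} we refine the argument to prove Theorem \ref{thm:structure} and Corollary \ref{cor:rows}. The remaining results are deduced in Section \ref{sec:pdim}, and Section \ref{sec:open} lists open questions.

\section{Definitions and background}\label{sec:prelim}

\subsection{Clique complexes}
We write $\Delta=\Delta(V)$. A $k$-face is a clique with $k+1$ vertices, and the empty set is a clique. For $\tau\subseteq V$ let $N(\tau)$ be the set of vertices adjacent to every vertex of $\tau$. Thus $N(\emptyset)=V$ and $N(\tau)\cap\tau=\emptyset$. A clique $\tau$ has link $\Delta(N(\tau))$ and \emph{degree} $|N(\tau)|$.

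Chain complexes are augmented and have integer coefficients unless a field is named. We fix an orientation of each face, and write $C_k$ and $Z_k$ for the groups of $k$-chains and $k$-cycles. Note that $\Delta(S)$ is $(-1)$-acyclic exactly when $S\neq\emptyset$. A chain \emph{avoids} a set of faces if its coefficients on those faces are zero.

\subsection{Betti numbers and depth}
The Betti table has $\beta_{i,i+k}$ in row $k$ and column $i$. A nonzero entry is \emph{extremal} if all other entries weakly below and to the right of it vanish. Hochster's formula \cite[Theorem 5.5.1]{BH} states that
\begin{equation}\label{eq:hochster}
\beta_{i,j}(R/I_G)=\sum_{|S|=j}\dim_\kk\tilde H_{j-i-1}(\Delta(S);\kk).
\end{equation}
As observed in \cite{DN}, together with the Auslander--Buchsbaum formula it gives
\begin{equation}\label{eq:kappa}
n-\pdim(R/I_G)=\depth(R/I_G)=\min_{k\ge-1}\big(k+1+\kappa^k_\kk(G)\big).
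\end{equation}
Here $\kappa_\kk^{-1}(G)=n$, and $\kappa^k_\kk(G)=\infty$ if no set $T$ qualifies. Hochster's formula for local cohomology \cite[Theorem 5.3.8]{BH} gives a second description:
\begin{equation}\label{eq:links}
\depth(R/I_G)=\min\big\{|\tau|+i+1:\ \tau\text{ a clique},\ \tilde H_i(\Delta(N(\tau));\kk)\ne0\big\}.
\end{equation}
Taking $\tau$ maximal and $i=-1$ shows that $\depth(R/I_G)\le\iota(G)$.

\subsection{Random graphs and random clique complexes}
A \emph{$q$-random subset} of a set contains each element independently with probability $q$. If $X$ is binomial with mean $\mu$, then by the Chernoff bounds $e^{-\mu}(e\mu/y)^y$ is an upper bound for $\Pr(X\le y)$ when $0<y\le\mu$, and for $\Pr(X\ge y)$ when $y\ge\mu$. In particular, for every $\eps>0$ there is $b>0$ such that, for large $n$,
\begin{equation}\label{eq:chernoff}
\Pr(X\le3b\nu)\le e^{-(1-\eps)\nu}\qquad\text{whenever }\mu=(1-o(1))\nu .
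\end{equation}

The following known results are needed only for Corollary \ref{cor:extremal} and the statements on Kahle's conjectures.

\begin{theorem}\label{thm:known}
Fix $d,k\ge1$ and let $G\sim G(n,p)$. Each of the following holds w.h.p.
\begin{enumerate}
\item If $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$, then $\tilde H_d(\Delta;\Q)\ne0$ \cite{Kah09}, and every induced subcomplex of $\Delta$ collapses to a complex of dimension at most $d$ \cite[proof of Theorem 1]{DN}.
\item If $p=o(n^{-1/(d+1)})$, then $\Delta$ collapses to a complex of dimension at most $d$ \cite[Theorem 2.1 and Remark 2.2]{New}.
\item If $np^{k+1}\ge(k/2+1)\log n+(k/2)\log\log n+\omega(1)$, then $G$ has no maximal clique of size $k+1$ \cite[Lemma 2.1]{Kah14}.
\end{enumerate}
\end{theorem}

The two collapsibility statements build on work of Malen \cite{Mal}.

\section{Cones and the filling of cycles}\label{sec:cones}

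In this section we find convenient generators for cycles, and we give a criterion for new vertices to fill them all. Throughout, $k\ge0$.

\subsection{Generators for cycles}
Let $G$ be any graph and $A\subseteq V$. Filter the augmented chain complex of $\Delta$ by the number of vertices of a face that lie outside $A$. Grouping faces by their part outside $A$, we see that the $s$th quotient of this filtration has homology
\begin{equation}\label{eq:filtration}
\bigoplus_{\tau}\tilde H_{i-s}\big(\Delta(A\cap N(\tau))\big)
\end{equation}
in degree $i$, where $\tau$ runs over the cliques of size $s$ in $V\setminus A$.

\begin{lemma}\label{lem:push}
Let $j\ge0$. Suppose that $\Delta(A\cap N(\tau))$ is $(k-|\tau|)$-acyclic for every clique $\tau\subseteq V\setminus A$ with $j<|\tau|\le k+1$. Then every $k$-cycle of $\Delta$ is homologous to one whose faces each have at most $j$ vertices outside $A$.
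\end{lemma}

\begin{proof}
The group \eqref{eq:filtration} vanishes for $i=k$ and all $s>j$. So for these $s$, the inclusion of step $s-1$ of the filtration into step $s$ is surjective on homology in degree $k$.
\end{proof}

Call $S\subseteq V$ a \emph{$k$-base} of $G$ if $\Delta(S\cap N(\tau))$ is $(k-1-|\tau|)$-acyclic for every clique $\tau\subseteq V\setminus S$ with $0\le|\tau|\le k$. If $S\subseteq U\subseteq V$, then a $k$-base $S$ of $G$ is also a $k$-base of $G[U]$.

\begin{lemma}\label{lem:cone}
Let $S$ be a $k$-base of $G$. Then $\Delta$ is $(k-1)$-acyclic, and there is a homomorphism $z\colon C_k(\Delta)\to Z_k(\Delta)$ with the following properties.
\begin{enumerate}
\item $z(y)=y$ for every $k$-cycle $y$.
\item For every $k$-face $\sigma$, the chain $z(\sigma)-\sigma$ is supported on faces of $\Delta(S\cup\sigma)$ that meet $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any clique $\tau$, applying \eqref{eq:filtration} to $G[S\cup\tau]$ with $A=S$ shows that $\Delta(S\cup\tau)$ is $(k-1)$-acyclic. For faces $\tau$ with $0\le|\tau|\le k$ we choose, by induction on $|\tau|$, chains $\psi(\tau)\in C_{|\tau|}(\Delta(S\cup\tau))$ such that
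\[
\partial\psi(\tau)=\tau-\psi(\partial\tau),
\]
where $\psi$ is extended linearly. This is possible because, by induction, the right side is a cycle of $\Delta(S\cup\tau)$ of degree $|\tau|-1\le k-1$.

A cycle $y$ of degree at most $k-1$ now equals $\partial\psi(y)$, so $\Delta$ is $(k-1)$-acyclic. Put $z(\sigma)=\sigma-\psi(\partial\sigma)$. This is a cycle, and (1) is immediate. If $|\tau|=k$, then every $k$-face of $\Delta(S\cup\tau)$ meets $S$, which gives (2).
\end{proof}

\subsection{Adding random vertices}
Fix a graph on a vertex set $U$, a subgroup $Z\subseteq Z_k(\Delta(U))$, and $p\in[0,1]$. For $L\subseteq U$ let $Z[L]$ be the group of cycles in $Z$ supported on $\Delta(L)$. A \emph{test map} is a surjective homomorphism $\pi\colon Z\to E$, with $E$ a vector space over a finite prime field, that vanishes on those elements of $Z$ that are boundaries in $\Delta(U)$. We say that $Z$ \emph{has rate} $\rho\in[0,1]$ if every test map satisfies
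\[
\E\dim\pi(Z[L])\ge\rho\dim E,
\]
where $L$ is a $p$-random subset of $U$. Since $Z[L]$ increases with $L$, it is enough to prove this inequality for a random set that contains each vertex independently with probability at most $p$.

\begin{lemma}\label{lem:fill}
Suppose that $Z$ has rate $\rho$. Let $W$ be a set of new vertices, with $|U|+|W|\le n$. Join each vertex of $W$ to each vertex of $U$ independently with probability $p$, and add any edges inside $W$. Then, with probability at least
\[
1-4n^{2k+2}e^{-\rho|W|/2},
\]
every element of $Z$ is a boundary in $\Delta(U\cup W)$.
\end{lemma}

\begin{proof}
We may assume that there are no edges inside $W$. List $W$ as $w_1,\dots,w_m$, let $\Gamma_t=\Delta(U\cup\{w_1,\dots,w_t\})$, and let $Q_t$ be the image of $Z$ in $\tilde H_k(\Gamma_t)$. Then $Q_{t+1}$ is a quotient of $Q_t$, and each $Q_t$ is generated by at most $n^{k+1}$ elements.

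Let $\ell$ be a prime and condition on $\Gamma_t$. The map $Z\to Q_t/\ell Q_t$ is a test map. The neighborhood $L$ of $w_{t+1}$ is a $p$-random subset of $U$, and every cycle in $Z[L]$ bounds a cone in $\Gamma_{t+1}$. Hence
\begin{equation}\label{eq:decay}
\E\big[\dim (Q_{t+1}/\ell Q_{t+1})\mid\Gamma_t\big]\le(1-\rho)\dim (Q_t/\ell Q_t).
\end{equation}

Put $h=\lfloor m/2\rfloor$. By \eqref{eq:decay} and Markov's inequality, $Q_h/2Q_h=0$ except with probability at most $n^{k+1}e^{-\rho h}$. Condition on a complex $\Gamma_h$ for which this holds. Then $Q_h$ is finite, so it lies in the torsion subgroup of the cokernel of $\partial\colon C_{k+1}(\Gamma_h)\to C_k(\Gamma_h)$. If this matrix has rank $r$, the order of that subgroup is the greatest common divisor of its $r\times r$ minors. By Hadamard's inequality it is at most $(k+2)^{r/2}$. As $r\le\binom n{k+1}$, at most $n^{k+1}$ primes divide $|Q_h|$.

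For each such prime $\ell$, apply \eqref{eq:decay} to the remaining steps. We find that $Q_m/\ell Q_m=0$ except with probability at most $n^{k+1}e^{-\rho h}$. If all these quotients vanish, then $Q_m=0$. The total failure probability is at most $(1+n^{k+1})n^{k+1}e^{-\rho h}\le4n^{2k+2}e^{-\rho m/2}$.
\end{proof}

\section{Integral homology and depth in all dimensions}\label{sec:uniform}

In this section we prove Theorem \ref{thm:dense}. It follows from the next estimate, whose constant does not depend on $k$ or $p$.

\begin{theorem}\label{thm:uniform}
For every $x>1$ there is $c\in(0,1/2)$ such that for all $k\ge-1$, $n\ge0$, and $0<p\le1$,
\[
\Pr\big(\Delta(n,p)\text{ is not $k$-acyclic}\big)\le(n+1)^{5(k+1)}\exp\big(-cn(p/x)^{k+1}\big).
\]
\end{theorem}

\begin{proof}
Choose $\eta\in(0,1/10)$ with $(1-7\eta)x\ge1$, choose an integer $j\ge1$ with $x^j\ge2/\eta$, and set $c=\eta^{j+1}/4$. We induct on $k$. The case $k=-1$ is clear.

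We first record a consequence of the bound for an index $i$. Let $M$ be binomial with parameters $m\le n$ and $q$. For $0\le t\le c$ we have $\E e^{-tM}\le\exp(-mq(1-e^{-t}))\le\exp(-(1-c)tmq)$. Therefore
\begin{equation}\label{eq:mixed}
\Pr\big(\Delta(M,p)\text{ is not $i$-acyclic}\big)\le(n+1)^{5(i+1)}\exp\big(-(1-c)c\,mq\,(p/x)^{i+1}\big).
\end{equation}

Now let $k\ge0$ and $\mu=cn(p/x)^{k+1}$. The claimed bound is at least $1$ if $cn\le k+1$, so assume that $cn>k+1$. Partition $V$ into sets $A,B,W$ with $|A|=|W|=\lceil\eta n\rceil\le2\eta n$, and put $U=A\cup B$. Let $S$ be a $(1-\eta)p$-random subset of $B$, independent of $G$. Consider the following properties of $G$.
\begin{enumerate}
\item[(i)] Given $G[U]$, the set $S$ is a $k$-base of $G[U]$ with probability at least $1/2$.
\item[(ii)] $\Delta(A\cap N(\tau))$ is $(k-|\tau|)$-acyclic for all $\tau\subseteq B$ with $j<|\tau|\le k+1$.
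\item[(iii)] $\Delta(U\cap N(\tau))$ is $(k-|\tau|)$-acyclic for all $\tau\subseteq W$ with $1\le|\tau|\le k+1$.
\end{enumerate}

Fix $\tau\subseteq U$ of size $s\le k$. The set $S\cap N(\tau)$ is a $(1-\eta)p^{s+1}$-random subset of $B\setminus\tau$, independent of the edges inside $B\setminus\tau$, and $|B\setminus\tau|\ge(1-5\eta)n$. By \eqref{eq:mixed} with $i=k-1-s$, the probability that $S$ is not a $k$-base of $G[U]$ is at most
\[
\sum_{s=0}^kn^s(n+1)^{5(k-s)}\exp\big(-(1-7\eta)x^{s+1}\mu\big)\le2(n+1)^{5k}e^{-\mu}.
\]
By Markov's inequality, (i) fails with probability at most $4(n+1)^{5k}e^{-\mu}$.

For (ii) and (iii) we use \eqref{eq:mixed} with $i=k-s$ and $q=p^s$, where $s=|\tau|$. The exponential factors are at most $\exp(-(1-c)\eta x^s\mu)$ and $\exp(-(1-c)(1-2\eta)x^s\mu)$ respectively. In the relevant ranges of $s$ both are at most $e^{-\mu}$. So each of (ii) and (iii) fails with probability at most
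\[
\sum_{s=1}^{k+1}n^s(n+1)^{5(k+1-s)}e^{-\mu}\le2(n+1)^{5k+1}e^{-\mu}.
\]

Properties (i) and (ii) depend only on $G[U]$. We claim that when they hold, $Z=Z_k(\Delta(U))$ has rate $\frac12\eta^jp^{k+1}$. Let $\pi\colon Z\to E$ be a test map. Let $S'$ be a further independent random set, containing each vertex of $A$ with probability $p$ and each vertex of $B$ with probability $\eta p$. Then $S\cup S'$ contains each vertex independently with probability at most $p$.

Condition on an outcome of $S$ that is a $k$-base of $G[U]$, and take $z$ from Lemma \ref{lem:cone}. By (ii) and Lemma \ref{lem:push}, each element of $Z$ is homologous in $\Delta(U)$ to a cycle $y=\sum y_\sigma\sigma$ whose faces have at most $j$ vertices in $B$. Since $y=\sum y_\sigma z(\sigma)$, the vectors $\pi(z(\sigma))$ with $|\sigma\cap B|\le j$ span $E$. Choose a basis among them before exposing $S'$. Each chosen face $\sigma$ lies in $S'$ with probability at least $\eta^jp^{k+1}$, and in that case $z(\sigma)\in Z[S\cup S']$. Linearity of expectation and (i) prove the claim.

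We now condition on $G[U]$ satisfying (i) and (ii), and apply Lemma \ref{lem:fill}. The map $\tilde H_k(\Delta(U))\to\tilde H_k(\Delta)$ is zero except with probability at most
\[
4n^{2k+2}\exp(-\eta^{j+1}np^{k+1}/4)\le4n^{2k+2}e^{-\mu}.
\]
Under (iii), Lemma \ref{lem:push} with $U$ in place of $A$ and $0$ in place of $j$ shows that this map is surjective. Finally, by induction, $\Delta$ is $(k-1)$-acyclic except with probability at most $(n+1)^{5k}e^{-\mu}$. The failure probabilities sum to at most $13(n+1)^{5k+2}e^{-\mu}\le(n+1)^{5k+5}e^{-\mu}$.
\end{proof}

\begin{corollary}\label{cor:uniform}
Let $x$ and $c$ be as in Theorem \ref{thm:uniform}, let $1\le k+1\le n/2$, and let $G\sim G(n,p)$. With probability at least
\[
1-2(n+1)^{5(k+1)}\exp\big(-cn(p/x)^{k+1}/4\big),
\]
we have $\depth(R/I_G)\ge k+2$ over every field.
\end{corollary}

\begin{proof}
By \eqref{eq:links} and the universal coefficient theorem, it suffices that $\Delta(N(\tau))$ be $(k-s)$-acyclic for every $\tau\subseteq V$ of size $s\le k+1$. Apply \eqref{eq:mixed} with $i=k-s$, $m=n-s$, and $q=p^s$, and sum over $\tau$.
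\end{proof}

For $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$, the case $k=d-1$ gives $\pdim(R/I_G)\le n-(d+1)$ over all fields w.h.p., which closes the gap in \cite{DN}. For $d\ge3$ the complex is w.h.p.\ simply connected \cite{Kah09}, so Theorems \ref{thm:uniform} and \ref{thm:known}(2) also give the bouquet of spheres conjecture for these $p$. We prove both statements in their full range in Section \ref{sec:pdim}.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Assume that $\eps<1$ and let $\Lambda=\log n/\log(1/p)$. Then $\Lambda\to\infty$, and $\Lambda\le C\log n$ for some constant $C$. Take $k+1=\lfloor(1-\eps)\Lambda\rfloor$ and $x=e^{\eps/(2C)}$. We have $n(p/x)^{k+1}\ge n^{\eps/2}$, while $(n+1)^{5(k+1)}=e^{O(\log^2n)}$. The lower bound follows from Corollary \ref{cor:uniform}.

For the upper bound, scan the vertices in order and keep each one that is adjacent to all those kept so far. This produces a maximal clique. Once $r$ vertices are kept, each later vertex is kept with conditional probability at most $p^r$. Hence $\Pr(\iota(G)>r)\le np^r$, which tends to $0$ for $r=\lfloor(1+\eps)\Lambda\rfloor$.
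\end{proof}

\section{Sharp thresholds and vertex connectivity}\label{sec:sharp}

In this section we prove Theorem \ref{thm:structure} and Corollary \ref{cor:rows}. We fix $k\ge0$ and $\gamma>0$, and assume throughout that $G\sim G(n,p)$ with
\begin{equation}\label{eq:standing}
p\le n^{-\gamma},\qquad\lambda:=np^{k+1}\ge\gamma\log n .
\end{equation}
We take $n$ large, and all asymptotic estimates are uniform over such $p$. Put
\[
\Phi_i=\prod_{t=0}^i(np^t)=n^{i+1}p^{\binom{i+1}2}.
\]
This bounds the expected number of $i$-faces, and $1=\Phi_{-1}\le\Phi_0\le\dots\le\Phi_k$. The next statement has the correct constant in the exponent, and we prove it by induction on $k$.

\begin{proposition}\label{prop:tail}
Under \eqref{eq:standing}, the probability that $\Delta(n,p)$ is not $k$-acyclic is at most $\Phi_ke^{-(1-o(1))\lambda}$.
\end{proposition}

In Lemma \ref{lem:robust} and Proposition \ref{prop:main} we assume Proposition \ref{prop:tail} for all smaller nonnegative values of $k$ and all $\gamma$. For $k=0$ nothing is assumed. Once the induction is complete, all three statements hold unconditionally.

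\subsection{Robust bases}
Call $S\subseteq V$ \emph{robust} if $S\setminus Y$ is a $k$-base of $G$ for every $Y\subseteq V$ with $|Y|\le\lambda p^{1/3}$.

\begin{lemma}\label{lem:robust}
Fix $\theta\in(0,1]$, and let $S$ be a $\theta p$-random subset of $V$, independent of $G$. Then
\[
\Pr(S\text{ is not robust})\le\Phi_{k-1}e^{-(\theta-o(1))\lambda}.
\]
\end{lemma}

\begin{proof}
Fix $\eps\in(0,\theta)$, a set $Y$ as above, and a set $\tau\subseteq V$ of size $s\le k$. The size $M$ of $(S\setminus Y)\cap N(\tau)$ is binomial with mean $(\theta-o(1))np^{s+1}$. The complex on this set is distributed as $\Delta(M,p)$, and it is independent of whether $\tau$ is a clique. We claim that it fails to be $(k-1-s)$-acyclic with probability at most
\begin{equation}\label{eq:linkbound}
\frac{\Phi_{k-1}}{\Phi_{s-1}}\,e^{-(\theta-\eps-o(1))\lambda}.
\end{equation}

For $s=k$ this is the usual bound on $\Pr(M=0)$. For $s<k$ the mean of $M$ is $\Omega(\lambda/p)$, so $(\theta-\eps)np^{s+1}\le M\le2np^{s+1}$ except with probability $e^{-\omega(\lambda)}$. For such $M$ we have $Mp^{k-s}\ge(\theta-\eps)\lambda$. Thus Proposition \ref{prop:tail} applies on $M$ vertices, with $k-1-s$ in place of $k$ and $(\theta-\eps)\gamma$ in place of $\gamma$. Its prefactor is
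\[
M^{k-s}p^{\binom{k-s}2}\le(np^s)^{k-s}p^{\binom{k-s}2}=\Phi_{k-1}/\Phi_{s-1}.
\]
This proves \eqref{eq:linkbound}.

The expected number of $s$-cliques is at most $\Phi_{s-1}$. There are $e^{o(\lambda)}$ choices of $Y$, since $p^{1/3}\log n\to0$. A union bound finishes the proof, because $\eps$ was arbitrary.
\end{proof}

\subsection{Cycles that avoid faces of small degree}
Let $b>0$, let $T\subseteq V$, and let $F$ be a set of $k$-faces of $\Delta(V\setminus T)$. Call the pair $(T,F)$ \emph{$b$-tame} if
\begin{itemize}
\item $|T|\le2\lambda$ and $|F|\le p^{-1/2}$, and
\item every $k$-face of $\Delta(V\setminus T)$ outside $F$ lies in at least $b\lambda$ faces of $\Delta(V\setminus T)$ of dimension $k+1$ that contain no member of $F$.
\end{itemize}

\begin{proposition}\label{prop:main}
Fix $b,\eps>0$. With probability at least $1-\Phi_{k-1}e^{-(1-\eps)\lambda}$, the following hold for every $b$-tame pair $(T,F)$.
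\begin{enumerate}
\item[(a)] $G$ has a $k$-base disjoint from $T$ and from every member of $F$.
\item[(b)] Every $k$-cycle of $\Delta(V\setminus T)$ that avoids $F$ is a boundary in $\Delta(V\setminus T)$.
\end{enumerate}
\end{proposition}

Near the threshold we must spend almost all of the neighborhood of a new vertex on finding a base. To compensate, we use the relations given by $(k+1)$-faces to raise the rate by an unbounded factor. This gain also lets us treat all sets $T$ at once.

\begin{proof}
Fix $\eta>0$ so small that
\[
7\eta\le\eps,\qquad4(k+2)\eta\le1,\qquad(8\eta)^{b\gamma/2}\le e^{-(k+2)}.
\]
Let $\theta=(1-2\eta)^2$ and $D=\lceil\sqrt{\log n}\,\rceil$. Then $D\to\infty$, $D=o(\lambda)$, and $Dp\to0$.

For $U\subseteq V$, consider families of $k$-faces of $\Delta(U)$ in which each member lies in at least $D$ faces of $\Delta(U)$ of dimension $k+1$ whose $k$-faces all belong to the family. Such families are closed under unions. Let $\mathcal C(U)$ be the largest one, and let $Z_U$ be the group of $k$-cycles supported on $\mathcal C(U)$. Call $U$ \emph{usable} if, with probability at least $1/2$, a $(1-2\eta)p$-random subset of $U$ contains a $k$-base $S_0$ of $G[U]$ such that all $k$-faces of $\Delta(U)$ meeting $S_0$ belong to $\mathcal C(U)$. These notions depend only on $G[U]$.

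\medskip\noindent
\emph{Step 1: if $U$ is usable, then $Z_U$ has rate $\frac14D(\eta p)^{k+1}$.}
Let $\pi\colon Z_U\to E$ be a test map. Take independent random subsets $S$, $A$, and $S''$ of $U$ with densities $(1-2\eta)p$, $1/D$, and $\eta p$ respectively. Let $S'$ be an $\eta Dp$-random subset of $A$. The set $L=S\cup S'\cup S''$ contains each vertex independently with probability at most $p$.

Condition on an outcome of $S$ that contains a base $S_0$ as in the definition, and apply Lemma \ref{lem:cone} to $G[U]$ and $S_0$. For $\sigma\in\mathcal C(U)$ we have $z(\sigma)\in Z_U$, and the vectors $v_\sigma=\pi(z(\sigma))$ span $E$. Let $E_A$ be the span of those $v_\sigma$ for which $\sigma$ meets $A$.

Fix $\sigma\in\mathcal C(U)$. With probability at least $1-(1-1/D)^D\ge1/2$, some $a\in A$ extends $\sigma$ to a $(k+1)$-face whose $k$-faces all lie in $\mathcal C(U)$. The boundary of this face is fixed by $z$ and is sent to zero by $\pi$. Its $k$-faces other than $\sigma$ contain $a$, so $v_\sigma\in E_A$. Applying this to a basis of $E$ chosen among the $v_\sigma$, we get $\E\dim E_A\ge\frac12\dim E$.

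Now condition on $A$ too, and choose a basis of $E_A$ among the $v_\sigma$ with $\sigma$ meeting $A$. Each chosen face lies in $S'\cup S''$ with probability at least $\eta Dp\cdot(\eta p)^k$, and then $z(\sigma)\in Z_U[L]$. Taking expectations proves the assertion of Step 1.

\medskip\noindent
\emph{Step 2: two properties of $G$.}
Choose disjoint random sets $U,W\subseteq V$, independently of $G$, as follows. Each vertex independently goes to $U$ with probability $1-2\eta$, to $W$ with probability $\eta$, and to neither with probability $\eta$. Call $(U,W)$ \emph{bad} if $U$ is usable, $|W|\ge\eta n/2$, and some element of $Z_U$ is not a boundary in $\Delta(U\cup W)$. Condition on $U$, $W$, and $G[U]$, and apply Step 1 and Lemma \ref{lem:fill}. This gives
\[
\Pr\big((U,W)\text{ is bad}\big)\le4n^{2k+2}\exp\big(-D\eta^{k+2}\lambda/16\big)=e^{-\omega(\lambda)}.
\]
By Markov's inequality, except with probability $e^{-\omega(\lambda)}$ the graph $G$ satisfies
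\begin{equation}\label{eq:P1}
\Pr\big((U,W)\text{ is bad}\mid G\big)\le\eta^{2\lambda}e^{-\lambda}.
\end{equation}

Let $S$ now be a $\theta p$-random subset of $V$. Since $\theta>1-4\eta$, Lemma \ref{lem:robust} and Markov's inequality show that, except with probability at most $\Phi_{k-1}e^{-(1-6\eta)\lambda}$, the graph $G$ satisfies
\begin{equation}\label{eq:P2}
\Pr(S\text{ is not robust}\mid G)\le e^{-\eta\lambda}.
\end{equation}
The two exceptional probabilities sum to at most $\Phi_{k-1}e^{-(1-\eps)\lambda}$.

For the rest of the proof we fix a graph $G$ satisfying \eqref{eq:P1} and \eqref{eq:P2}, and a $b$-tame pair $(T,F)$. Only the auxiliary sets are random from now on, and the estimates are uniform in $G$, $T$, and $F$.

Let $Y$ be the union of $T$ and the members of $F$. Then
\[
\E|S\cap Y|\le p\big(2\lambda+(k+1)p^{-1/2}\big)=o(\lambda p^{1/3}).
\]
So with probability $1-o(1)$ the set $S$ is robust and $|S\cap Y|\le\lambda p^{1/3}$, in which case $S\setminus Y$ is a $k$-base. We have shown the following, which implies (a).
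\begin{quote}
$(\ast)$ With probability $1-o(1)$, a $\theta p$-random subset of $V\setminus T$ contains a $k$-base of $G$ disjoint from every member of $F$.
\end{quote}

\noindent
\emph{Step 3: conditioned on $U\cup W$ being disjoint from $T$, with probability $1-o(1)$ every $k$-cycle of $\Delta(U)$ that avoids $F$ is a boundary in $\Delta(V\setminus T)$.}
The conditioning event has probability $\eta^{|T|}\ge\eta^{2\lambda}$, and it does not affect the vertices outside $T$. By \eqref{eq:P1}, the conditional probability that $(U,W)$ is bad is at most $e^{-\lambda}$. Also $|W|\ge\eta n/2$ with probability $1-o(1)$, because $|T|=o(n)$.

A $k$-face of $\Delta(V\setminus T)$ outside $F$ has $m\ge b\lambda$ vertices in $V\setminus T$ that extend it to a $(k+1)$-face containing no member of $F$. The probability that at least half of them lie outside $U$ is at most
\[
2^m(2\eta)^{m/2}=(8\eta)^{m/2}\le n^{-(k+2)}.
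\]
With probability $1-o(1)$ this happens for no face. As $b\lambda/2\ge D$, the family $\mathcal C(U)$ then contains every $k$-face of $\Delta(U)$ outside $F$.

A $(1-2\eta)p$-random subset of $U$ is, averaged over $U$, a $\theta p$-random subset of $V\setminus T$. By $(\ast)$ and Markov's inequality, with probability $1-o(1)$ the set $U$ is such that this subset contains a base as in $(\ast)$ with conditional probability at least $1/2$. Faces that meet such a base are not in $F$. Together with the previous paragraph, this shows that $U$ is usable with probability $1-o(1)$.

When all these events occur, the $k$-cycles of $\Delta(U)$ that avoid $F$ lie in $Z_U$. Since $(U,W)$ is not bad, they are boundaries in $\Delta(U\cup W)\subseteq\Delta(V\setminus T)$.

\medskip\noindent
\emph{Step 4: proof of (b).}
Place each vertex of $V\setminus T$ independently in one of the classes $W_1,W_1',\dots,W_{k+2},W_{k+2}'$, each with probability $\eta$, and otherwise in a class $U_0$. For $1\le i\le k+2$ put $U_i=V\setminus(T\cup W_i\cup W_i')$. Each pair $(U_i,W_i)$ has the conditional distribution of Step 3. The set $U_0$ is a random subset of $V\setminus T$ of density at least $1/2\ge\theta p$.

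By a union bound we can therefore fix an outcome in which the conclusion of Step 3 holds for every $U_i$ with $i\ge1$, and $U_0$ contains a base $S_0$ as in $(\ast)$. Apply Lemma \ref{lem:cone} to $G[V\setminus T]$ and $S_0$.

Let $y=\sum y_\sigma\sigma$ be a $k$-cycle of $\Delta(V\setminus T)$ that avoids $F$. A face $\sigma$ in its support has $k+1$ vertices, so it lies in $U_i$ for some $i\ge1$. Since $S_0\subseteq U_i$, the cycle $z(\sigma)$ lies in $\Delta(U_i)$. It avoids $F$, because its faces other than $\sigma$ meet $S_0$. Thus $z(\sigma)$ is a boundary in $\Delta(V\setminus T)$, and so is $y=\sum y_\sigma z(\sigma)$.
\end{proof}

We can now complete the induction.

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Given $\eps>0$, choose $b$ as in \eqref{eq:chernoff}. The probability that some $k$-face has degree less than $b\lambda$ is at most $\Phi_ke^{-(1-\eps)\lambda}$. If there is no such face, then $(\emptyset,\emptyset)$ is $b$-tame. For this pair, conclusions (a) and (b) of Proposition \ref{prop:main} and Lemma \ref{lem:cone} show that $\Delta$ is $k$-acyclic. The failure probability is at most $2\Phi_ke^{-(1-\eps)\lambda}$, and $\eps$ was arbitrary.
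\end{proof}

\subsection{Homology after deleting vertices}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
After decreasing $\gamma$ we may assume \eqref{eq:standing}. Choose $\eps>0$ with
\[
(1-\eps)a_k>\frac k2+1-\frac1{5(k+1)},
\]
and choose $b$ as in \eqref{eq:chernoff}. For every fixed $C$ and large $n$ we have $\lambda^Ce^{-(1-\eps)\lambda}\le n^{-k/2-1+1/(5k+5)}$. Also $\Phi_k=n^{k/2+1}\lambda^{k/2}$, $\Phi_{k-1}=\Phi_kp/\lambda$, and $p=(\lambda/n)^{1/(k+1)}$. It follows that
\begin{equation}\label{eq:small}
\Phi_{k-1}e^{-(1-\eps)\lambda}\to0,\qquad p^{1/2}\Phi_ke^{-(1-\eps)\lambda}\to0,\qquad\lambda^2\Phi_ke^{-2(1-\eps)\lambda}\to0 .
\end{equation}
By the first limit, the conclusion of Proposition \ref{prop:main} holds w.h.p.\ for all $(b/2)$-tame pairs.

Call a $k$-face \emph{light} if its degree is at most $3b\lambda$. Call distinct $k$-faces $\sigma_1,\sigma_2$ \emph{close} if there are a $k$-face $\sigma$ and vertices $u,v\in N(\sigma)$, possibly equal, with $\sigma_1\subseteq\sigma\cup\{u\}$ and $\sigma_2\subseteq\sigma\cup\{v\}$. We claim that w.h.p.
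\begin{enumerate}
\item[(i)] there are at most $p^{-1/2}$ light faces;
\item[(ii)] no two light faces are close;
\item[(iii)] any $k+2$ vertices have at most $b\lambda$ common neighbors;
\item[(iv)] $k$-faces exist, and $\delta_k(G)\le2\lambda$.
\end{enumerate}

Property (i) follows from \eqref{eq:chernoff}, the second limit in \eqref{eq:small}, and Markov's inequality.

For (ii), the expected number of choices of $(\sigma,u,v,\sigma_1,\sigma_2)$ is $O(\lambda^2\Phi_k)$. For each choice, the number of vertices of $N(\sigma_1)\cup N(\sigma_2)$ outside $\sigma\cup\{u,v\}$ is binomial with mean $(2-o(1))\lambda$, independently of the edges inside $\sigma\cup\{u,v\}$. If both faces are light, this number is at most $6b\lambda$. Now use \eqref{eq:chernoff} with $\nu=2\lambda$ and the third limit in \eqref{eq:small}.

Property (iii) fails with probability at most $n^{k+2}(ep/b)^{b\lambda}=o(1)$.

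For (iv), note that $np^k\ge n^\gamma$. So w.h.p.\ every set of $i\le k$ vertices has $(1+o(1))np^i$ common neighbors, and the number of $k$-faces is $(1+o(1))\Phi_k/(k+1)!$. The expected number of $k$-faces of degree greater than $2\lambda$ is $o(\Phi_k)$, and (iv) follows.

Suppose that all these properties hold, and let $|T|\le\delta_k(G)$. Let $F$ be the set of $k$-faces $\sigma$ of $\Delta(V\setminus T)$ with $|N(\sigma)\setminus T|<b\lambda$. If $\sigma_1,\sigma_2\in F$ are distinct, then (iii) gives
\[
|N(\sigma_1)|+|N(\sigma_2)|-b\lambda\le|N(\sigma_1)\cup N(\sigma_2)|\le|T|+2b\lambda\le|N(\sigma_1)|+2b\lambda,
\]
so $\sigma_2$ is light. Thus either $|F|\le1$ or all members of $F$ are light. In both cases $|F|\le p^{-1/2}$ and no two members of $F$ are close.

It follows that a $k$-face outside $F$ lies in at most one $(k+1)$-face that contains a member of $F$. Hence $(T,F)$ is $(b/2)$-tame. By Proposition \ref{prop:main}(a), the graph $G[V\setminus T]$ has a $k$-base disjoint from the members of $F$. Lemma \ref{lem:cone} shows that $\Delta(V\setminus T)$ is $(k-1)$-acyclic, and it provides a map $z$.

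Let $F_0\subseteq F$ be the set of $k$-faces that are maximal in $\Delta(V\setminus T)$. Boundaries avoid $F_0$, so reading the coefficients of a cycle on $F_0$ defines a homomorphism
\[
\tilde H_k(\Delta(V\setminus T))\longrightarrow\Z^{F_0}.
\]
It is surjective, since the cycles $z(\sigma)$ with $\sigma\in F_0$ map to the standard basis.

To see that it is injective, let $y$ be a cycle that avoids $F_0$. Each $\sigma\in F\setminus F_0$ lies in a $(k+1)$-face of $\Delta(V\setminus T)$. That face contains no other member of $F$, because no two members are close. Subtracting multiples of the boundaries of these faces turns $y$ into a cycle that avoids $F$. This cycle is a boundary by Proposition \ref{prop:main}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rows}]
Let $|T|\le\delta_k(G)$. By Theorem \ref{thm:structure} and the universal coefficient theorem, $\dim_\kk\tilde H_k(\Delta(V\setminus T);\kk)$ is the number of $k$-faces $\sigma$ disjoint from $T$ with $N(\sigma)\subseteq T$. There are none if $|T|<\delta_k(G)$. If $|T|=\delta_k(G)$, they are exactly the $k$-faces with $N(\sigma)=T$. Now sum over $T$ in \eqref{eq:hochster}.
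\end{proof}

\section{Projective dimension, extremal Betti numbers, and homotopy type}\label{sec:pdim}

In this section we deduce Theorem \ref{thm:pdim}, Corollary \ref{cor:extremal}, and Theorem \ref{thm:kahle}.

\subsection{Projective dimension and extremal Betti numbers}

\begin{proof}[Proof of Theorem \ref{thm:pdim}]
Let $r\ge1$ be the least integer with $np^r<a_{r-1}\log n$. For large $n$ we have $r\le\lceil1/\gamma\rceil$, so by passing to subsequences we may assume that $r$ is constant.

Corollary \ref{cor:rows} applies to every $k$ with $0\le k\le r-2$. A maximal clique containing a face $\sigma$ lies in $\sigma\cup N(\sigma)$. So w.h.p., for these $k$ and every field,
\[
k+1+\kappa_\kk^k(G)=k+1+\delta_k(G)\ge\iota(G).
\]
The terms of \eqref{eq:kappa} with $k\ge r-1$ are at least $r$. Thus $\min\{\iota(G),r\}\le\depth(R/I_G)\le\iota(G)$, and it remains to show that $\iota(G)\le r$ w.h.p.

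This is a second moment calculation, as in \cite[Lemma 2.2]{Kah14}. Let $X$ count the maximal cliques of size $r$. Since $np^{r+1}\to0$,
\[
\E X=\binom nrp^{\binom r2}(1-p^r)^{n-r}=(1+o(1))\frac{\Phi_{r-1}}{r!}e^{-np^r}.
\]
The choice of $r$ gives $\Phi_{s-1}\ge n$ for $1\le s\le r$. If $np^r\le1$, then $\E X=\Omega(n)$. Otherwise $\Phi_{r-1}\ge n^{(r+1)/2}$, and $\E X=\Omega(n^{1/(10r)})$. In both cases $\E X\to\infty$.

Two $r$-sets that share $s<r$ vertices are both maximal cliques with probability at most
\[
p^{2\binom r2-\binom s2}(1-2p^r+p^{r+1})^{n-2r}\le(1+o(1))\,p^{2\binom r2-\binom s2}e^{-2np^r}.
\]
Therefore
\[
\frac{\E X^2}{(\E X)^2}\le\frac1{\E X}+1+o(1)+\sum_{s=1}^{r-1}O(1/\Phi_{s-1})=1+o(1),
\]
and $X>0$ w.h.p.

Finally, if $p=n^{-\alpha}$ with $1/(d+1)\le\alpha<1/d$, then $r=d+1$. W.h.p.\ every set of at most $d$ vertices has a common neighbor, so $\iota(G)=d+1$.
\end{proof}

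\begin{proof}[Proof of Corollary \ref{cor:extremal}]
By Theorem \ref{thm:pdim}, Theorem \ref{thm:known}(1), and \eqref{eq:hochster}, w.h.p.\ the Betti table over every field vanishes to the right of column $n-d-1$ and below row $d+1$. In particular the reduced homology of $\Delta$ over every field is concentrated in degree $d$. The corner entry $\beta_{n-d-1,n}=\dim_\kk\tilde H_d(\Delta;\kk)$ is then the absolute value of the reduced Euler characteristic of $\Delta$. So it does not depend on $\kk$, and it is nonzero by Theorem \ref{thm:known}(1).
\end{proof}

\subsection{Kahle's conjectures}

\begin{proof}[Proof of Theorem \ref{thm:kahle}]
If $p\le n^{-1/(2k+2)}$, part (1) follows from Theorem \ref{thm:structure} with $T=\emptyset$ and Theorem \ref{thm:known}(3). For larger $p$ we have $np^{k+1}\ge\sqrt n$, and it follows from Theorem \ref{thm:uniform}.

For part (2) we first show that $\Delta$ is w.h.p.\ simply connected. Fix a vertex $u$ and let $S$ be its neighborhood, a $p$-random subset of $V\setminus\{u\}$. By Lemma \ref{lem:robust} with $\theta=1$ and the first limit in \eqref{eq:small}, w.h.p.\ $S$ is a $k$-base of $G[V\setminus\{u\}]$. Call the vertices outside $S\cup\{u\}$ \emph{far}. Since $k\ge2$, any two adjacent far vertices have a common neighbor in $S$, and $\Delta(S\cap N(v))$ is connected for every far vertex $v$.

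Take a closed edge path based at $u$. Replace each edge between two far vertices by the path through a common neighbor in $S$. Every far vertex $v$ on the path now lies between two vertices of $S\cap N(v)$. Replace each such passage by a path inside $S\cap N(v)$. These moves are homotopies, and the resulting loop lies in the star of $u$, which is contractible. So $\Delta$ is simply connected.

By part (1) and the Hurewicz theorem, $\Delta$ is $(d-1)$-connected. By Theorem \ref{thm:known}(2) it is homotopy equivalent to a complex of dimension at most $d$, so $\tilde H_d(\Delta)$ is free and all higher homology vanishes. Spheres representing a basis of $\tilde H_d(\Delta)\cong\pi_d(\Delta)$ give a homology isomorphism from a wedge of $d$-spheres to $\Delta$. By Whitehead's theorem this map is a homotopy equivalence.
\end{proof}

\section{Further remarks and open questions}\label{sec:open}

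\subsection{Exact depth for dense graphs}
For $p=n^{-o(1)}$ bounded away from $1$ we have proved only that $\depth(R/I_G)=(1-o(1))\iota(G)$. Does equality hold w.h.p., for instance when $p=1/2$? The argument of Section \ref{sec:sharp} does not reach this case. Its rate loses a factor $\eta^{k+1}$, which the gain $D$ cannot offset when $k$ has order $\log n$.

\subsection{The random graph process}
Theorem \ref{thm:pdim} holds for each sequence $p(n)\le n^{-\gamma}$. One can ask whether, w.h.p., the equality $\depth(R/I_G)=\iota(G)$ holds at every step of the random graph process up to density $n^{-\gamma}$. Near the thresholds our failure probabilities are too large for a union bound over all steps.

\end{document}
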